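\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathbb A}
\newcommand{\Orb}{\mathcal O}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{From the Argument Shift Method to Complete Integrability of All Slodowy Slices and Finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
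\maketitle

\begin{abstract}
We prove that the transverse Poisson structure at any nilpotent element of a complex semisimple Lie algebra admits a completely integrable system of quasihomogeneous polynomials which lifts to commuting elements of the finite $W$-algebra. We also show that every symplectic leaf of a Slodowy slice is polynomially integrable. The proof adjoins free variables so that the bracket becomes linear, shifts the argument, and then removes the added variables by a cancellation theorem for the Weyl algebra.
\end{abstract}
{\small\noindent{\bf Mathematics Subject Classification (2020).} 17B08, 17B35, 17B63, 17B80, 37J35, 53D17.}

\section{Introduction}

A Poisson bracket that depends linearly on one coordinate belongs to a Poisson pencil, and the Casimirs of the pencil supply functions in involution. Mishchenko and Fomenko used this to construct polynomial completely integrable systems on semisimple Lie algebras \cite{MF}. Vinberg asked whether these systems lift to the enveloping algebra \cite{Vin}, and lifts were found in \cite{Ryb,FFT}. The existence of complete commutative families is now known for every finite-dimensional Lie algebra, both classically \cite{Sad} and in the enveloping algebra \cite{Yak}.

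The same question arises for the transverse Poisson structure at a nilpotent element $e$ of a semisimple Lie algebra $\g$ of rank $\ell$. This is a polynomial, generally nonlinear, bracket on the Slodowy slice $S$. Its quantization is the finite $W$-algebra $\W=U(\g,e)$ \cite{Pre,GG}. A completely integrable system on $S$ consists of
\[
b(e)=\tfrac12(\dim\g^e+\ell)
\]
independent functions in involution. The problem is to find such a system among polynomials, and to lift it to $\W$.

In type $A$ the problem is solved by the Gelfand--Tsetlin subalgebra coming from shifted Yangians \cite{BK,FMO}. Dinar studied the classical problem in arbitrary type \cite{D20}. He applied the argument shift method on the slice and obtained complete systems in examples and for an infinite family of distinguished nilpotent elements of semisimple type. The results of \cite{PPY,AP} concern the centralizer $\g^e$, that is, the linear part of the transverse structure. To our knowledge, neither the classical nor the quantum problem has been settled for arbitrary $e$. The difficulty is that the bracket on $S$ has too few linear directions (see Example \ref{E8}).

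Our first step resembles an idea in \cite{D25}. The classical $W$-algebra of $\mathfrak{gl}_r$ is that of $\mathfrak{sl}_r$ together with one free field. Its bracket is quadratic in the generator of degree $r-1$. Dinar removes the quadratic term by a nonlinear change of generators involving the free field, and a shift along that generator then gives a new Poisson pencil. Thus adjoining free variables can create linear directions.

We adjoin to $S$ as many free variables as the dimension of the orbit of $e$. By the decomposition theorems of Weinstein \cite{Wei} and Losev \cite{Lo1}, a formal change of coordinates then makes the bracket linear in every direction, so all shifts become available. The resulting integrals are formal series which involve the added variables. We first replace them by polynomials, taking lowest terms for a positive grading. We then remove the added variables one pair at a time. The last step is the main new ingredient. If $\cc(A)$ denotes the largest transcendence degree of a commutative subalgebra of $A$, and $\A_1$ is the Weyl algebra, we prove that
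\[
\cc(\A_1\otimes A)=\cc(A)+1
\]
for the algebras that we need, together with the Poisson analogue (Theorem \ref{cancel}). Lowest terms of invariants at a nilpotent element, for a different filtration, were used in \cite{PPY}, and limits of shift algebras appear in \cite{Vin}.

The outcome is the following. For every $\g$ and every $e$, the algebra $\W$ contains $b(e)$ commuting elements whose symbols form a polynomial completely integrable system on $S$, and no commutative subalgebra has larger transcendence degree (Theorem \ref{main}). Every symplectic leaf of $S$, generic or not, carries a polynomial integrable system (Theorem \ref{leaves}). More generally, polynomial integrability passes from a Poisson variety to its conical transverse slices (Theorem \ref{slices}). The proofs are the same for all types and all orbits.

Sections 2 and 3 collect the known results that we use. Section 4 shows that passing to leading terms preserves transcendence degree. We adjoin the free variables in Section 5 and remove them in Section 6. The main theorems are proved in Section 7, and Section 8 contains some remarks.

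All algebras are unital and defined over $\C$, and varieties are irreducible.

\section{Involutive subalgebras and the argument shift}

We treat associative and Poisson algebras in parallel.

\begin{definition}
Let $A$ be an associative domain or a Poisson domain. A subalgebra is \emph{involutive} if it is commutative, respectively Poisson commutative. We write $\cc(A)$ for the supremum of the transcendence degrees of the involutive subalgebras of $A$.
\end{definition}

\begin{definition}
A \emph{PBW algebra} is an associative algebra $A$ with an exhaustive filtration $\C=F_0A\subset F_1A\subset\cdots$ such that $\gr A$ is a commutative polynomial ring in finitely many homogeneous generators of positive degree. The \emph{symbol} of a nonzero element is its leading term in $\gr A$.
\end{definition}

Let $\A_k$ be the Weyl algebra generated by $p_1,q_1,\dots,p_k,q_k$ with $[p_i,q_j]=\delta_{ij}$, filtered by giving each generator degree $1$. Its Poisson counterpart is $\C[V]$, where $V=\C^{2k}$ and $\{p_i,q_j\}=\delta_{ij}$. If $A$ is a PBW algebra, so is $\A_k\otimes A$.

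Let $\g$ be semisimple of rank $\ell$, with adjoint group $G$. We identify $\g$ with $\g^*$ by the Killing form and denote the Lie--Poisson bracket by $\Pi$. Let $P_1,\dots,P_\ell$ be homogeneous generators of $\C[\g]^G$. For $\mu\in\g$, the constant vector field $\partial_\mu$ satisfies $\Lie^2_{\partial_\mu}\Pi=0$, so $\Pi+\lambda\Lie_{\partial_\mu}\Pi$ is a Poisson pencil. Its Casimirs are $P_i(\xi+\lambda\mu)$. Their coefficients in $\lambda$ generate an involutive subalgebra $\mathcal A_\mu\subset\C[\g]$ containing all $P_i$.

\begin{theorem}\label{MFthm}
Put $b(0)=\frac12(\dim\g+\ell)$.
\begin{enumerate}
\item[(a)] \cite{MF} For regular semisimple $\mu$, we have $\trdeg\mathcal A_\mu=b(0)$, and the restriction of $\mathcal A_\mu$ to a generic adjoint orbit has transcendence degree $b(0)-\ell$.
\item[(b)] \cite{Ryb,FFT} For regular semisimple $\mu$, there is a commutative subalgebra $\widehat{\mathcal A}_\mu\subset U(\g)$ with $\gr\widehat{\mathcal A}_\mu=\mathcal A_\mu$. In particular, $\trdeg\widehat{\mathcal A}_\mu\ge b(0)$.
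\item[(c)] \cite{Bol,CM,PY} For every adjoint orbit $\Orb$ there is $\mu$ such that the restriction of $\mathcal A_\mu$ to $\Orb$ has transcendence degree $\frac12\dim\Orb$.
\end{enumerate}
\end{theorem}

Part (c) combines Bolsinov's criterion with the theorem that every centralizer in $\g$ has index $\ell$. We use it only in Theorem \ref{leaves}.

\section{Slodowy slices and finite $W$-algebras}

Fix an $\mathfrak{sl}_2$-triple $\{e,h,f\}$ in $\g$ and put
\[
S=e+\g^f,\qquad 2k=\dim G\cdot e,\qquad b(e)=\tfrac12(\dim S+\ell)=b(0)-k.
\]
We recall some facts from \cite{Pre,GG,DSV}. The map $G\times S\to\g$ is a submersion. The transverse Poisson bracket on $S$ is polynomial, and its symplectic leaves are the connected components of the intersections $\Orb\cap S$ with adjoint orbits. Such a leaf has dimension $\dim\Orb-2k$. The action
\[
\rho(t)\xi=t^2\Ad(t^{-h})\xi,\qquad t\in\C^*,
\]
contracts $S$ to $e$. It defines the Kazhdan grading of $\C[S]$, in which the linear coordinates have degrees at least $2$ and the bracket has degree $-2$.

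The finite $W$-algebra $\W=U(\g,e)$ is a PBW algebra with $[F_i\W,F_j\W]\subset F_{i+j-2}\W$ and $\gr\W=\C[S]$ as graded Poisson algebras. It contains central elements with symbols $P_1|_S,\dots,P_\ell|_S$, and these symbols are algebraically independent.

Generic leaves have codimension $\ell$ in $S$. At a generic point, the differentials of functions in involution span an isotropic subspace for a form with $\ell$-dimensional kernel. Hence
\begin{equation}\label{upper}
\cc(\C[S])\le b(e).
\end{equation}

For a graded algebra $R=\bigoplus_{i\ge0}R_i$ we write $\widehat R=\prod_{i\ge0}R_i$. We grade $\C[V\times S]$ using the Kazhdan grading on $S$ and $\deg p_i=\deg q_i=1$. The product bracket then has degree $-2$.

\begin{theorem}[\cite{Wei}]\label{weinstein}
There is a Poisson isomorphism from the completed local ring of $\g$ at $e$ onto $\widehat{\C[V\times S]}$ whose composition with the specialization $p=q=0$ is restriction to $S$.
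\end{theorem}

The last property is obtained by choosing the Darboux functions in the ideal of $S$. Indeed, take $p$ in this ideal with $dp(e)\ne0$. Its Hamiltonian field is not tangent to $S$ at $e$, so it is transverse to a smooth hypersurface containing $S$. Solve $\{p,q\}=1$ with $q=0$ on that hypersurface, split off the pair $(p,q)$ as in \cite{Wei}, and repeat.

For the quantum version, put
\[
U_\hbar=T(\g)[\hbar]\big/\big(\xi\otimes\eta-\eta\otimes\xi-\hbar^2[\xi,\eta]\big),\qquad
R=\bigoplus_{i\ge0}\hbar^iF_i(\A_k\otimes\W).
\]
We identify $U_\hbar$ with the subalgebra of $U(\g)[\hbar]$ generated by $\hbar$ and $\hbar^2\g$. Both algebras are graded by the power of $\hbar$. We have $U_\hbar/\hbar U_\hbar=\C[\g]$ and $R/\hbar R=\C[V\times S]$.

\begin{theorem}[\cite{Lo1}, Theorem 3.3.1; see also \cite{Lo2}]\label{losev}
The completion of $U_\hbar$ at the preimage of the maximal ideal of $e$ is isomorphic to $\widehat R$ as a topological $\C[\hbar]$-algebra.
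\end{theorem}

Modulo $\hbar$, this gives an isomorphism from the completed local ring of $\g$ at $e$ onto $\widehat{\C[V\times S]}$. We will not use any equivariance of these isomorphisms.

\begin{example}\label{E8}
Let $e$ be a minimal nilpotent element in $E_8$. Then $\dim S=190$ and $b(e)=99$. The coordinate along $f$ has Kazhdan degree $4$, and the entries of the bracket have degree at most $6$. So the bracket is affine along $f$. However, $P_i(\xi+\lambda f)$ has degree at most $\frac12\deg P_i$ in $\lambda$, and $\sum\deg P_i=128$. The Casimirs of this pencil therefore give at most $8+64=72$ functions.
\end{example}

\section{Leading terms}

A \emph{valuation} on an algebra $A$ is a map $\nu$ from $A\setminus\{0\}$ to a totally ordered abelian group such that
\[
\nu(\C^*)=0,\qquad\nu(ab)=\nu(a)+\nu(b),\qquad\nu(a+b)\le\max(\nu(a),\nu(b))\quad\text{if }a+b\ne0.
\]
It defines a graded domain $\gr_\nu A$, and each nonzero $a$ has a leading term $\bar a\in\gr_\nu A$. Elements with distinct values are linearly independent.

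The two lemmas of this section are standard in spirit. The first is a form of Abhyankar's inequality \cite{Abh}, and the second is the counting argument behind Newton--Okounkov bodies \cite{KK}.

\begin{lemma}\label{abh}
Let $A$ be a commutative domain of finite transcendence degree with a valuation $\nu$. Then $\trdeg\gr_\nu A\le\trdeg A$. If equality holds, then $\trdeg\gr_\nu B=\trdeg B$ for every subalgebra $B\subset A$.
\end{lemma}

\begin{proof}
Suppose that $\bar a_1,\dots,\bar a_m$ are algebraically independent over $\gr_\nu B$. Consider a sum $\sum b_Ia^I$ with $b_I\in B$ not all zero. The leading terms of the summands of largest value add up to a nonzero element, so the sum is nonzero. Thus $a_1,\dots,a_m$ are algebraically independent over $B$, and
\[
\trdeg\gr_\nu A-\trdeg\gr_\nu B\le\trdeg A-\trdeg B.
\]
Taking $B=\C$ gives the first claim, and hence also $\trdeg\gr_\nu B\le\trdeg B$. If equality holds for $A$, the displayed inequality gives the opposite bound.
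\end{proof}

For a subspace $T\subset A$, let $T^d$ be the span of all products of at most $d$ elements of $T$.

\begin{definition}
A valuation with values in $\Z^N$, equipped with some total group order, is \emph{tame} if the following conditions hold.
\begin{enumerate}
\item[(i)] If $\nu(a)=\nu(b)$, there is $c\in\C$ such that $a=cb$ or $\nu(a-cb)<\nu(a)$.
\item[(ii)] For each finite-dimensional $T\subset A$ there is a constant $C$ such that $\|\nu(a)\|\le Cd$ for all $d\geq1$ and all nonzero $a\in T^d$.
\end{enumerate}
\end{definition}

Let $A$ be a PBW algebra. Order the monomials of $\gr A$ first by degree and then lexicographically. Let $\nu_A(a)$ be the exponent vector of the largest monomial in the symbol of $a$. Then $\nu_A$ is a tame valuation, and $\|\nu_A(a)\|\le i$ for $a\in F_iA$, where we use the $\ell^1$-norm.

\begin{lemma}\label{growth}
Let $\nu$ be a tame valuation on an associative algebra $A$, and let $B\subset A$ be a commutative subalgebra. Elements of $B$ with linearly independent values are algebraically independent, and $\trdeg B$ equals the rank of the group generated by $\nu(B\setminus\{0\})$.
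\end{lemma}

\begin{proof}
Distinct monomials in elements with linearly independent values have distinct values. This proves the first claim and shows that the rank $r$ is at most $\trdeg B$.

Conversely, let $b_1,\dots,b_n\in B$ be algebraically independent, and let $T$ be their span. By (i), the space $T^d$ takes exactly $\dim T^d=\binom{n+d}{n}$ values. By (ii), these values lie in a ball of radius $Cd$ in a fixed lattice of rank $r$. Thus $\binom{n+d}{n}=O(d^r)$, and $n\le r$.
\end{proof}

\section{Adding free variables}

Under Theorem \ref{weinstein}, each $\partial_\mu$ becomes a formal vector field on $V\times S$ along which the product bracket is affine. This is the analogue of the change of generators in \cite{D25}. In this section we turn the resulting formal integrals into polynomial ones.

For a nonzero element of a completed graded algebra, we denote by $\ord$ the degree of its lowest nonzero homogeneous component. We call an affine Poisson variety $Y$ \emph{conical} if $\C[Y]$ is nonnegatively graded, $\C[Y]_0=\C$, and the bracket has degree $-2$.

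\begin{proposition}\label{addcl}
Let $X$ be an affine Poisson variety and $Y$ a conical one, with $\dim X=\dim Y+2k$. Suppose there is a Poisson homomorphism
\[
\Psi:\C[X]\longrightarrow\widehat{\C[V\times Y]}
\]
with dense image. Then $\cc(\C[V\times Y])\ge\cc(\C[X])$.
\end{proposition}

\begin{proof}
The function $\nu=-\ord$ is a valuation on the image $A$ of $\Psi$. By density, $\gr_\nu A=\C[V\times Y]$. Lemma \ref{abh} gives
\[
\dim X=\trdeg\gr_\nu A\le\trdeg A\le\dim X.
\]
Hence $\Psi$ is injective, and the second part of Lemma \ref{abh} applies to $A$.

Let $B\subset A$ be involutive. For $a,b\in B$, the component of $\{a,b\}$ in degree $\ord a+\ord b-2$ is $\{\bar a,\bar b\}$. So $\gr_\nu B$ is involutive, and it has the same transcendence degree as $B$.
\end{proof}

\begin{proposition}\label{addq}
We have $\cc(\A_k\otimes\W)\ge b(0)$.
\end{proposition}

\begin{proof}
Put $A=\A_k\otimes\W$, and let $\Phi:U_\hbar\to\widehat R$ be the map given by Theorem \ref{losev}. Let $m$ be the largest degree of a coordinate on $V\times S$.

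We first bound the order of $\Phi(a)$. Let $a\in U_\hbar$ be a nonzero element whose homogeneous components have degree at most $D$. Write $a=\hbar^ja'$, where $j\le D$ and $a'$ reduces modulo $\hbar$ to a nonzero polynomial on $\g$. This polynomial has degree at most $D$, so it vanishes at $e$ to order at most $D$. Its expansion in the coordinates of $V\times S$ therefore contains a monomial with at most $D$ factors. It follows that $\Phi(a)\ne0$ and
\begin{equation}\label{bound}
\ord\Phi(a)\le(m+1)D.
\end{equation}

Write the lowest component of $\Phi(a)$ as $\hbar^{i}\bar a$, where $i=\ord\Phi(a)$ and $0\ne\bar a\in F_iA$. Since $A$ is a domain, $\overline{ab}=\bar a\,\bar b$. Define
\[
\nu(a)=\big(-\ord\Phi(a),\ \nu_A(\bar a)\big),
\]
with the lexicographic order. This is a valuation on $U_\hbar$, and it inherits condition (i) from $\nu_A$. Condition (ii) follows from \eqref{bound} and the inequality $\|\nu_A(\bar a)\|\le\ord\Phi(a)$. So $\nu$ is tame.

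Let $\widehat{\mathcal A}_\mu$ be as in Theorem \ref{MFthm}(b), and put $B=U_\hbar\cap\widehat{\mathcal A}_\mu[\hbar]$. This algebra is commutative. It contains $\hbar$ and a multiple of each element of $\widehat{\mathcal A}_\mu$ by a power of $\hbar$, so $\trdeg B\ge b(0)+1$. By Lemma \ref{growth}, the values $\nu(a)$ with $a\in B$ span a lattice of rank at least $b(0)+1$. Dropping the first coordinate, the vectors $\nu_A(\bar a)$ span a lattice of rank at least $b(0)$.

The elements $\bar a$ with $a\in B$ commute with each other, because $a\mapsto\bar a$ is multiplicative. By Lemma \ref{growth}, they generate a commutative subalgebra of $A$ of transcendence degree at least $b(0)$.
\end{proof}

\section{Removing free variables}

We now show that one pair of free variables accounts for exactly one commuting integral.

\begin{theorem}\label{cancel}
If $A$ is a PBW algebra, then $\cc(\A_1\otimes A)=\cc(A)+1$. If $A$ is a finitely generated Poisson domain, then $\cc(\C[p,q]\otimes A)=\cc(A)+1$.
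\end{theorem}

Throughout this section, $[\cdot,\cdot]$ denotes the commutator in the first case and the Poisson bracket in the second. Put
\[
x=q,\qquad y=qp,\qquad\text{so that}\qquad[y,x]=x.
\]
After inverting $x$, the tensor product embeds in an algebra $\widetilde A$ whose elements are written uniquely as finite sums
\[
F=\sum_{i\in\Z,\ j\ge0}x^iy^ja_{ij},\qquad a_{ij}\in A.
\]
In the associative case, $y^jx^r=x^r(y+r)^j$.

Let $M=A[x^{\pm1},y]$ be the algebra with the same underlying space in which $x$ and $y$ are central, respectively Casimirs. For $F\ne0$, let $(i,j)$ be the lexicographically largest pair with $a_{ij}\ne0$. We call $a_{ij}$ the \emph{leading coefficient} of $F$, and we define
\[
\bar F=x^iy^ja_{ij}\in M,\qquad F'=x^iy^{j-1}a_{i,j-1}\in M,
\]
with $F'=0$ if $j=0$. For $u,v\in M$ put
\[
\pi(u,v)=x\,(\partial_yu\,\partial_xv-\partial_xu\,\partial_yv).
\]

\begin{lemma}\label{twoterms}
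If $[F,H]=0$ in $\widetilde A$, then the leading coefficients of $F$ and $H$ commute, and the following identity holds in $M$:
\begin{equation}\label{second}
[\bar F,H']-[\bar H,F']=-\pi(\bar F,\bar H).
\end{equation}
\end{lemma}

\begin{proof}
The algebra $\widetilde A$ is graded by the power of $x$, so the top components of $F$ and $H$ commute. Write them as
\[
x^i(y^ja+y^{j-1}a'+\cdots),\qquad x^r(y^sb+y^{s-1}b'+\cdots).
\]
In both cases the coefficient of $x^{i+r}y^{j+s}$ in their bracket is $[a,b]$. Hence $[a,b]=0$. The coefficient of $x^{i+r}y^{j+s-1}$ is then
\[
[a,b']+[a',b]+(jr-is)\,ab.
\]
Its vanishing is \eqref{second}.
\end{proof}

\begin{lemma}\label{indep}
Suppose that an involutive subalgebra $B\subset\widetilde A$ contains $n$ algebraically independent elements. Then there are $F_1,\dots,F_n\in B$ such that $\bar F_1,\dots,\bar F_n$ are algebraically independent.
\end{lemma}

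\begin{proof}
In the Poisson case, $F\mapsto(i,j)$ is a valuation whose graded algebra is $M$. Since $\trdeg M=\trdeg\widetilde A$, Lemma \ref{abh} applies.

In the associative case, the formula $\nu(F)=(i,j,\nu_A(a_{ij}))$, with the lexicographic order, defines valuations on both $\widetilde A$ and $M$, and $\nu(F)=\nu(\bar F)$. Both are tame. Indeed, a product of $d$ elements of a fixed finite-dimensional subspace involves only exponents $|i|,j\le Cd$ and coefficients in $F_{Cd}A$. By Lemma \ref{growth}, we can choose $F_1,\dots,F_n\in B$ with linearly independent values. Their leading terms commute by Lemma \ref{twoterms}, and they are algebraically independent by Lemma \ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cancel}]
Adjoining $q$ to an involutive subalgebra of $A$ proves the inequality $\ge$.

Conversely, let $B\subset\widetilde A$ be involutive and contain $n$ algebraically independent elements. Let $L\subset A$ be generated by the leading coefficients of the nonzero elements of $B$. By Lemma \ref{twoterms}, $L$ is involutive. We claim that $\trdeg L\ge n-1$, which proves the theorem.

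Suppose that $\trdeg L\le n-2$. Then the commutative domain $\Lambda=L[x^{\pm1},y]\subset M$ has transcendence degree at most $n$. Choose $F_1,\dots,F_n$ as in Lemma \ref{indep}, and put $u_i=\bar F_i\in\Lambda$. Both $x$ and $y$ are algebraic over $\C(u_1,\dots,u_n)$. Take nonzero polynomials $P$ and $Q$ in $z_0,\dots,z_n$, of least degree in $z_0$, such that
\[
P(x,u_1,\dots,u_n)=0,\qquad Q(y,u_1,\dots,u_n)=0.
\]
For $0\le i\le n$, define elements of $\Lambda$ by
\[
\alpha_i=\partial_{z_i}P(x,u),\qquad\beta_i=\partial_{z_i}Q(y,u).
\]
By minimality, $\alpha_0\ne0$ and $\beta_0\ne0$. The restriction of $\pi$ to $\Lambda$ is a derivation in each argument, so the chain rule gives
\begin{equation}\label{nonzero}
\sum_{i,j=1}^n\alpha_i\beta_j\,\pi(u_i,u_j)=\alpha_0\beta_0\,\pi(x,y)=-\alpha_0\beta_0\,x\ne0.
\end{equation}
We will show that the left-hand side vanishes, using the identities
\begin{equation}\label{ident}
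[u_i,F_j']-[u_j,F_i']=-\pi(u_i,u_j)
\end{equation}
provided by Lemma \ref{twoterms}.

\emph{The Poisson case.} Since $x$ and $y$ are Casimirs of $M$, the chain rule shows that
\[
\sum_{i=1}^n\alpha_i[u_i,w]=0,\qquad\sum_{j=1}^n\beta_j[u_j,w]=0\qquad\text{for all }w\in M.
\]
Multiplying \eqref{ident} by $\alpha_i\beta_j$ and summing contradicts \eqref{nonzero}.

\emph{The associative case.} The commutative ring $\Lambda\otimes\Lambda$ acts on $M$ by $(\lambda\otimes\lambda')w=\lambda w\lambda'$. Put $\delta\lambda=\lambda\otimes1-1\otimes\lambda$. Then $\delta\lambda$ acts as $[\lambda,\cdot\,]$, and $\delta x$ and $\delta y$ act as zero. Write
\[
P(z)-P(z')=\sum_{i=0}^nP_i(z,z')(z_i-z_i'),\qquad\text{so that}\qquad P_i(z,z)=\partial_{z_i}P(z).
\]
Substitute $z=(x\otimes1,u\otimes1)$ and $z'=(1\otimes x,1\otimes u)$. We obtain elements $\widetilde\alpha_i\in\Lambda\otimes\Lambda$ with
\[
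\widetilde\alpha_0\,\delta x+\sum_{i=1}^n\widetilde\alpha_i\,\delta u_i=0.
\]
Thus $\sum_{i\ge1}\widetilde\alpha_i\,\delta u_i$ annihilates $M$. Moreover, $\widetilde\alpha_i$ acts on $\Lambda\subset M$ as multiplication by $\alpha_i$. In the same way, $Q$ gives elements $\widetilde\beta_j$ such that $\sum_{j\ge1}\widetilde\beta_j\,\delta u_j$ annihilates $M$ and $\widetilde\beta_j$ acts on $\Lambda$ as multiplication by $\beta_j$.

Apply $\widetilde\alpha_i\widetilde\beta_j$ to \eqref{ident} and sum over $i,j\geq1$. The left-hand side becomes
\[
\Big(\sum_i\widetilde\alpha_i\,\delta u_i\Big)\sum_j\widetilde\beta_jF_j'-\Big(\sum_j\widetilde\beta_j\,\delta u_j\Big)\sum_i\widetilde\alpha_iF_i'=0.
\]
Since $\pi(u_i,u_j)\in\Lambda$, the right-hand side becomes $-\sum\alpha_i\beta_j\,\pi(u_i,u_j)$. This contradicts \eqref{nonzero}.
\end{proof}

\begin{example}
Let $A=U(\mathfrak{sl}_2)$, with $[h,e]=2e$ and Casimir element $\Omega$. The elements
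\[
\Omega,\qquad 2qp-h,\qquad qe
\]
commute in $\A_1\otimes A$. Their leading terms are $\Omega$, $2y$ and $xe$, and their leading coefficients generate $\C[\Omega,e]$. Only one integral is lost, although the leading terms involve both $x$ and $y$.
\end{example}

\begin{example}
The order on the monomials matters. Let $A$ be a second Weyl algebra, with $[p_2,q_2]=1$. The elements $p+p_2$ and $q-q_2$ commute. If monomials are ordered by total degree in $p$ and $q$, both leading coefficients equal $1$. With the order used above, they are $p_2$ and $1$.
\end{example}

\section{Integrable systems on Slodowy slices}

\begin{theorem}\label{main}
Let $\g$ be a complex semisimple Lie algebra of rank $\ell$, and let $e\in\g$ be any nilpotent element. There are pairwise commuting elements
\[
H_1,\dots,H_{b(e)}\in U(\g,e),\qquad b(e)=\tfrac12(\dim\g^e+\ell),
\]
with algebraically independent symbols. These symbols form a completely integrable system of quasihomogeneous polynomials on $S$. The elements $H_1,\dots,H_\ell$ can be taken central, with symbols $P_1|_S,\dots,P_\ell|_S$. Moreover,
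\[
\cc(U(\g,e))=\cc(\C[S])=b(e).
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{cancel} to the PBW algebras $\A_j\otimes\W$ for $j=0,\dots,k-1$. Together with Proposition \ref{addq}, this gives
\[
\cc(\W)=\cc(\A_k\otimes\W)-k\ge b(0)-k=b(e).
\]
Let $B\subset\W$ be commutative. By Lemma \ref{growth}, it contains $\trdeg B$ elements with linearly independent values of $\nu_\W$. The largest monomials of their symbols have linearly independent exponents, so these symbols are algebraically independent. They are also in involution. Hence $\cc(\W)\le\cc(\C[S])$, and \eqref{upper} shows that both numbers equal $b(e)$.

Now take $B$ of transcendence degree $b(e)$ and adjoin the center of $\W$ to it. Then $\gr B$ is involutive, has transcendence degree $b(e)$, and contains the $P_i|_S$. Complete these functions to a transcendence basis of $\gr B$ consisting of symbols of elements of $B$. The corresponding elements are the required $H_i$.
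\end{proof}

The classical part of the argument uses nothing about Lie algebras, and it gives the following general statement.

\begin{theorem}\label{slices}
Let $X$ be an affine Poisson variety and $Y$ a conical one, with $\dim X=\dim Y+2k$. Suppose that the completed local ring of $X$ at some point admits a continuous surjective Poisson homomorphism onto $\widehat{\C[V\times Y]}$. If $X$ carries $n$ algebraically independent regular functions in involution, then $Y$ carries $n-k$ such functions, and they can be chosen homogeneous.
\end{theorem}

\begin{proof}
The ring $\C[X]$ is dense in its completion, so Proposition \ref{addcl} applies. Using Theorem \ref{cancel} $k$ times, we obtain an involutive subalgebra $B\subset\C[Y]$ with $\trdeg B\ge n-k$. The top homogeneous components of its elements are in involution. By Lemma \ref{abh}, applied to the degree valuation, they generate an algebra of the same transcendence degree.
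\end{proof}

A complete system on $S$ need not remain complete on a leaf of small dimension. Theorem \ref{slices} allows us to treat these leaves as well.

\begin{theorem}\label{leaves}
Let $\Sigma$ be any symplectic leaf of $S$, of dimension $2m$. There are $m$ quasihomogeneous polynomials on $S$ whose restrictions to $\Sigma$ are algebraically independent and in involution.
\end{theorem}

\begin{proof}
Let $\Orb$ be the adjoint orbit containing $\Sigma$, so that $\dim\Orb=2m+2k$. Put
\[
X=\overline{\C^*\Orb}\subset\g,\qquad Y=\overline{\rho(\C^*)\Sigma}\subset X\cap S.
\]
Both varieties are closures of unions of symplectic leaves, so their ideals are Poisson ideals. The variety $Y$ is conical and contains $e$.

Set $\varepsilon=0$ if $\Orb$ is nilpotent, and $\varepsilon=1$ otherwise. In the first case, $\Orb$ is stable under scaling and $\Sigma$ is stable under $\rho$. In the second case, some $P_i$ is a nonzero constant on $\Orb$, and so it is nonconstant on $X$ and on $Y$. In both cases
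\[
\dim X=2m+2k+\varepsilon,\qquad\dim Y=2m+\varepsilon.
\]

By Theorem \ref{MFthm}(c), some $\mathcal A_\mu$ contains $m+k$ functions whose differentials are generically independent along $\Orb$. If $\varepsilon=1$, we add the above $P_i$, whose differential vanishes along $\Orb$ but not in the scaling direction. Thus $\cc(\C[X])\ge m+k+\varepsilon$.

Let $I$ be the ideal generated by the ideal of $X$ in the completed local ring of $\g$ at $e$. We view it in $\widehat{\C[V\times S]}$ by Theorem \ref{weinstein}. It is a Poisson ideal, so it is stable under all $\partial_{p_i}$ and $\partial_{q_i}$. Its elements vanish on $\{0\}\times Y$, because $Y\subset X$. Hence all their Taylor coefficients in $p$ and $q$ vanish on $Y$. Restriction to $V\times Y$ therefore defines a continuous surjective Poisson homomorphism from the completed local ring of $X$ at $e$ onto $\widehat{\C[V\times Y]}$.

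Theorem \ref{slices} now gives $m+\varepsilon$ algebraically independent homogeneous functions $\varphi_i$ in involution on $Y$. We lift them to quasihomogeneous polynomials on $S$. If $\varepsilon=0$, then $Y=\overline\Sigma$ and we are done. If $\varepsilon=1$, pull them back by the dominant map $\C^*\times\Sigma\to Y$. The pullbacks are $t^{\deg\varphi_i}\varphi_i|_\Sigma$, and their differentials have generic rank $m+1$. Consequently the differentials of the $\varphi_i|_\Sigma$ have generic rank at least $m$.
\end{proof}

The variety $G\times S\subset G\times\g=T^*G$ is symplectic. Crooks and Rayan constructed integrable systems on it for regular $e$ \cite{CR}. We can now drop this assumption.

\begin{corollary}
For every nilpotent $e$, the symplectic variety $G\times S$ carries a completely integrable system of regular functions.
\end{corollary}

\begin{proof}
The projection to $S$ and the moment map $(g,\xi)\mapsto\Ad(g)\xi$ are Poisson maps up to sign, and functions pulled back by one commute with functions pulled back by the other. Pull back the $b(e)$ symbols of Theorem \ref{main} by the projection. By the moment map, pull back $b(0)-\ell$ elements of $\mathcal A_\mu$ that are independent on a generic orbit. The first family is constant along the factor $G$, while the second is generically independent along it. We obtain $b(e)+b(0)-\ell=\frac12\dim(G\times S)$ independent functions in involution.
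\end{proof}

\section{Conclusion and Remarks}

We have shown that every Slodowy slice is polynomially integrable, that a complete system can be quantized in the finite $W$-algebra, and that each symplectic leaf is polynomially integrable. Theorem \ref{main} extends to reductive Lie algebras by adjoining linear coordinates on the center. The transverse structure at an arbitrary element of $\g$ is the transverse structure at its nilpotent part inside the centralizer of its semisimple part \cite{DSV}. It is therefore polynomially integrable too.

In \cite{D25} the free field remains part of the final structure, and the result is a Poisson pencil. Here the pencil lives only on the formal neighbourhood in $V\times S$, and it is the integrals that descend to $S$. We do not claim that they are Casimirs of a pencil on $S$.

The Hamiltonians are iterated leading coefficients of polynomials in the shifted invariants. They depend on $\mu$, on the decomposition in Theorem \ref{losev}, and on the Darboux basis of $V$. Our proof gives neither closed formulas nor bounds on their degrees. It also leaves open whether they can be chosen so that the map $S\to\C^{b(e)}$ defined by their symbols is flat. Such a choice would make $U(\g,e)$ a free module over $\C[H_1,\dots,H_{b(e)}]$.

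\end{document}
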